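\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lem}[Teo]{Lemma}
\newtheorem{Pro}[Teo]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Rem}[Teo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Porosity and metric rectifiability]{Porosity and the optimal regularity for metric rectifiability of hypersurfaces in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

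\begin{abstract}
Let $n\ge2$ and let $\omega$ be a modulus of continuity. We show that all intrinsic regular hypersurfaces of $\He^n$ whose horizontal normal has modulus $\omega$ are rectifiable by Lipschitz images of subsets of a vertical hyperplane if and only if
$\int_0^{1/2}\omega(r)^{4/5}|\log r|^{-2/5}\,dr/r<\infty$.
When the integral converges, the maps can be chosen bi-Lipschitz. In particular, the modulus $|\log r|^{-\gamma}$ suffices exactly when $\gamma>3/4$. The weakest sufficient modulus previously known was a H\"older one. Both implications come from counting the holes that the domain of a parametrization must have.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The Heisenberg groups $\He^n$ are the simplest noncommutative stratified groups. Lipschitz images of Euclidean sets are too small to describe their hypersurfaces \cite{AK00}, and two other notions of rectifiability have been developed. Franchi, Serapioni and Serra Cassano \cite{FSSC01} use \emph{intrinsic regular hypersurfaces}, namely noncritical level sets of functions with continuous horizontal gradient (Definition~\ref{def:reg}). Pauls \cite{Pau04} and Cole and Pauls \cite{CP06} use Lipschitz images of subsets of a vertical hyperplane (Definition~\ref{def:rect}). The first notion describes boundaries of sets of finite perimeter, while the second depends only on the induced distance.

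It is a basic problem to decide how regular a hypersurface must be in order to be rectifiable in the second sense; see \cite{DFO22} and the survey \cite{Mat}. Euclidean $C^1$ surfaces of $\He^1$ were treated by Cole and Pauls \cite{CP06} and by Bigolin and Vittone \cite{BV10}. The latter also showed that an intrinsic regular surface need not admit bi-Lipschitz charts with open domain. For $n\ge2$, Antonelli and Le Donne \cite{ALD20} proved that $C^\infty$ hypersurfaces are bi-Lipschitz rectifiable, building on work of Le Donne and Young \cite{LDY}. The strongest positive result we know of is due to Di Donato, F\"assler and Orponen \cite{DFO22}.

\begin{Teo}\label{thm:DFO}
An intrinsic regular hypersurface of $\He^n$ with H\"older continuous horizontal normal is bi-Lipschitz rectifiable.
\end{Teo}

They asked whether the extra regularity can be dropped. The present paper determines exactly how much of it is needed when $n\ge2$. The answer is the condition
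\begin{equation}\label{cond}
\int_0^{1/2}\left(\frac{\omega(r)}{\sqrt{\log(1/r)}}\right)^{4/5}\frac{dr}{r}<\infty
\end{equation}
on the modulus of continuity $\omega$ of the horizontal normal. Our first and main result is that it suffices.

\begin{Teo}\label{thm:pos}
Let $n\ge2$ and let $\omega$ be a modulus satisfying \eqref{cond}. Then every hypersurface of class $C^{1,\omega}_H$ in $\He^n$ is bi-Lipschitz rectifiable.
\end{Teo}

Our second result is that \eqref{cond} cannot be weakened, even if the maps are only required to be Lipschitz and the hypersurface is a Euclidean $C^1$ cylinder over a plane curve.

\begin{Teo}\label{thm:neg}
Let $n\ge2$ and let $\omega$ be a modulus for which \eqref{cond} fails. Then there is $\ph\in C^1(\R)$ such that $S=\{y_n=\ph(x_1)\}\subset\He^n$ is of class $C^{1,\omega}_H$ and is purely unrectifiable.
\end{Teo}

For $\omega(r)=|\log r|^{-\gamma}$ near $0$, condition \eqref{cond} reads $\gamma>3/4$. Hence Dini continuity of the normal is more than enough, while the square Dini condition is not enough.

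In $\He^1$, it is shown in \cite{DFO22} that intrinsic Lipschitz graphs with extra H\"older regularity in the vertical variable $t$ are bi-Lipschitz rectifiable. Our construction weakens this hypothesis as well.

\begin{Teo}\label{thm:H1}
Let $n=1$ and let $\ph\colon\W\to\R$ be intrinsic Lipschitz with compact support. Suppose $|\ph(t,s)-\ph(t',s)|\le r\omega(r)$ whenever $|t-t'|\le r^2$, where $\omega$ is a modulus with $\int_0^1\omega(r)^{4/5}\,dr/r<\infty$. Then the graph of $\ph$ is bi-Lipschitz rectifiable.
\end{Teo}

We make no claim of sharpness for $n=1$, and we do not address the quantitative ``big pieces'' statements of \cite{DFO22}.

One step in our proof of Theorem~\ref{thm:neg} resembles the approach to differentiability of Magnani, Pinamonti and Speight \cite{MPS}, which adapts an argument of Preiss and Zaj\'i\v cek \cite{PZ01} to Lipschitz maps on measurable subsets of stratified groups. There one compares the behaviour of a map along a line with its behaviour along nearby parallel lines. A mismatch forces a hole in the set under consideration, so it can only occur on a $\sigma$-porous set. We make a similar comparison one derivative higher, for the vertical component of a parametrization. The holes are now too small to make any set porous, so we add up their sizes over all scales, as in the Marcinkiewicz integral \cite[Chapter~I]{Ste70}.

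The following informal count explains the exponents. A parametrization has to follow the characteristic curves of the hypersurface. Suppose the hypersurface oscillates by $\beta r$ at scale $r$. Following these curves for a time $mr$ produces a distortion $a=m\beta$. One can then start afresh, at the price of a hole of width $r\sqrt a$. Such holes occupy a proportion $\theta=\sqrt a/m$ of the domain, so that $\beta=\theta\sqrt a$. Over the dyadic scales, the proportions $\theta$ must be summable and the distortions $a$ square summable. This is possible precisely when $\beta\in\ell^{4/5}$. The logarithm in \eqref{cond} appears because $\omega(r)^2$ bounds the sum of $\beta^2$ over all scales below $r$.

To prove Theorem~\ref{thm:pos} we compose one correction for each scale, as in Reifenberg type parametrizations \cite{DT12}. Straightening characteristic curves goes back to \cite{CP06,BV10}, and absorbing errors in small gaps goes back to \cite{Alb91,LDY,DFO22}. There are two new ingredients. The corrections are exact contact maps on slabs much longer than the scale. They also contain a random jump which cancels their first order distortion on average, so that square summable distortions can be tolerated.

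The paper is organized as follows. Section~\ref{prel} contains definitions and the results that we quote. Section~\ref{straight} contains the main construction, from which Theorems~\ref{thm:pos} and~\ref{thm:H1} are deduced in Section~\ref{suff}. Theorem~\ref{thm:neg} is proved in Section~\ref{nec}. Two technical lemmas are proved in Section~\ref{app}.

\section{Preliminaries}\label{prel}

We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on the fixed data but not on the point or the scale. We write $A\approx B$ if $A\lesssim B\lesssim A$. Lebesgue measure is denoted by $|\cdot|$, and $\avg_Bg$ is the mean value of $g$ on $B$. Matrices carry the operator norm, and $C^j$ norms are Euclidean.

\subsection{Heisenberg groups and their hypersurfaces}

We realize $\He^n$ as $\R^n\times\R^n\times\R$ with
\[
(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+y\cdot x'),\qquad \delta_r(x,y,t)=(rx,ry,r^2t).
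\]
The left invariant fields $X_i=\partial_{x_i}+y_i\partial_t$ and $Y_i=\partial_{y_i}$ define the horizontal gradient $\nabla_H$ and the Carnot--Carath\'eodory distance $d$. Balls $B(p,r)$ and Hausdorff measures refer to $d$. For $p=(x,y,t)$ and $p'=(x',y',t')$ we have
\begin{equation}\label{dist}
d(p,p')\approx|x'-x|+|y'-y|+|t'-t-y\cdot(x'-x)|^{1/2}.
\end{equation}
All vertical hyperplanes are isometric, and we fix $\W=\{y_n=0\}$.

\begin{Def}\label{def:rect}
A set $S\subset\He^n$ is \emph{(bi-)Lipschitz rectifiable} if $\cH^{2n+1}$-almost all of it is covered by countably many (bi-)Lipschitz images of subsets of $\W$. It is \emph{purely unrectifiable} if it meets every Lipschitz image of a subset of $\W$ in an $\cH^{2n+1}$-null set.
\end{Def}

A \emph{modulus} is a nondecreasing concave function $\omega\colon(0,\infty)\to(0,\infty)$ with $\omega(0+)=0$. Note that $\omega(r)/r$ is nonincreasing. We set
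\begin{equation}\label{kappa}
v_\nu=\omega(2^{-2^\nu}),\qquad \kappa_\nu=2^{3\nu/5}v_\nu^{4/5}.
\end{equation}
Substituting $r=2^{-u}$ and splitting the range of $u$ dyadically shows that \eqref{cond} is equivalent to $\sum_\nu\kappa_\nu<\infty$.

\begin{Def}\label{def:reg}
A set $S\subset\He^n$ is an \emph{intrinsic regular hypersurface} if near each of its points it is the zero set of a continuous function $f$ such that $\nabla_Hf$ exists, is continuous and does not vanish. It is \emph{of class $C^{1,\omega}_H$} if in addition the horizontal normal $\mathbf n=\nabla_Hf/|\nabla_Hf|$ locally satisfies $|\mathbf n(p)-\mathbf n(p')|\lesssim\omega(d(p,p'))$ for $p,p'\in S$.
\end{Def}

Let $\G=\He^{n-1}$. We write points of $\He^n$ as $(q,s,\eta)$, where $s=x_n$, $\eta=y_n$ and $q\in\G$ collects the other coordinates. Thus $\W=\G\times\R$. For $\tau\in\R$, we denote by $q+\tau$ the point obtained by adding $\tau$ to the $t$ coordinate of $q$. This translation is an isometry, and $d(q,q+\tau)\approx|\tau|^{1/2}$.

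\begin{Def}
The \emph{graph} of $\ph\colon\Omega\subset\W\to\R$ is $\{(q,s,\ph(q,s)):(q,s)\in\Omega\}$. For $p=(q,s)$ and $p'=(q',s')$ in $\Omega$ let
\[
d_\ph(p,p')=|s'-s|+d\big(q+\ph(p)(s'-s),\,q'\big).
\]
We say that $\ph$ is \emph{intrinsic Lipschitz} on $\Omega$ if $|\ph(p')-\ph(p)|\lesssim d_\ph(p,p')$ there.
\end{Def}

\begin{Rem}\label{rem:graph}
Let $\ph$ be intrinsic Lipschitz on an open set $\Omega$. By \eqref{dist}, $d_\ph$ is comparable to the distance between the corresponding points of the graph. Small $d_\ph$-balls of radius $r$ have Lebesgue measure $cr^{2n+1}$. By the $5r$-covering lemma, the graph over a Lebesgue null set is therefore $\cH^{2n+1}$-null.
\end{Rem}

\begin{Rem}\label{rem:pieces}
Let $\Theta$ be a map from a separable metric space to a metric space. We call it \emph{bi-Lipschitz at $p$} if, for some integer $N$, we have $d(p,p')/N\le d(\Theta(p),\Theta(p'))\le Nd(p,p')$ whenever $d(p,p')<1/N$. The set of such points is a countable union of sets on which $\Theta$ is bi-Lipschitz. Indeed, it suffices to fix $N$ and cut into sets of diameter less than $1/N$.
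\end{Rem}

\subsection{Contact flows}

A function on $\G$ is \emph{affine} if it is an affine function of the coordinates $(x,y)$ alone. A diffeomorphism $\Psi$ of $\G$ is \emph{contact} if it preserves the span of the $X_i,Y_i$. The matrix of its differential in this frame is denoted by $D_H\Psi$. It is obtained by applying $X_i,Y_i$ to the $(x,y)$ components of $\Psi$. For a smooth function $u$ on $\G$ put
\[
V_u=u\,\partial_t+\sum_{i<n}\big((X_iu)Y_i-(Y_iu)X_i\big).
\]
Flows of such fields, possibly time dependent, are contact \cite{KR95}. Direct computation gives three further facts. First, $\operatorname{div}V_u=n\,\partial_tu$. Second, $V_P$ is right invariant when $P$ is affine. Third, in the chart $w\mapsto q\delta_rw$ the field $V_u$ becomes $V_{\tilde u}$, where $\tilde u(w)=r^{-2}u(q\delta_rw)$.

When $n=1$ we let $\G=\R$, with $d(t,t')=|t-t'|^{1/2}$ and $\delta_rt=r^2t$. Then affine functions are constants, $V_u=u\,\partial_t$, and $D_H\Psi$ stands for the $1\times1$ matrix $\Psi'$.

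\subsection{Differentiability and affine approximation}

For $n\ge2$ the group $\W=\He^{n-1}\times\R$ is stratified. We use Pansu's theorem \cite{Pan89} for measurable domains \cite{Mag01}, \cite[Theorem~1.1]{MPS}, together with the area formula \cite[Theorem~4.4]{Mag01}.

\begin{Teo}\label{thm:pansu}
Let $n\ge2$, let $A\subset\W$ be measurable and let $f\colon A\to\He^n$ be Lipschitz. At almost every $p\in A$ there is a homomorphism $L_p\colon\W\to\He^n$ commuting with dilations such that
\[
d\big(f(p)^{-1}f(pz),L_p(z)\big)=o(d(0,z))\qquad\text{as }z\to0,\ pz\in A.
\]
If $\cH^{2n+1}(f(A))>0$, then $L_p$ is injective for all $p$ in a set of positive measure.
\end{Teo}

Let $r_k=2^{-k}$. For $g\colon\G\to\R$ define
\[
b_k[g](q)=\min_{P\text{ affine}}\ \frac1{r_k}\avg_{B(q,6r_k)}|g-P|.
\]
The next statement is the first order $L^2$ case of the Dorronsoro inequality of F\"assler and Orponen \cite{FO20}, written with dyadic scales.

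\begin{Teo}\label{thm:dor}
If $n\ge2$ and $g\colon\G\to\R$ is Lipschitz with compact support, then $\sum_k\|b_k[g]\|_{L^2}^2\le C(n)\|\nabla_Hg\|_{L^2}^2$.
\end{Teo}

\section{Characteristic flows can be straightened outside sparse holes}\label{straight}

In this section $n\ge1$. We fix a modulus $\omega$ and a function $\ph\colon\W\to\R$, and write $\omega_k=\omega(r_k)$ and $b_k(q,s)=b_k[\ph(\cdot,s)](q)$. We assume the following.
\begin{enumerate}
\item[(A1)] $\ph$ is continuous with compact support, is Lipschitz in $q$ uniformly in $s$, and is intrinsic Lipschitz on an open set $\Omega$.
\item[(A2)] For all $(q,s)$ and $r>0$ there is an affine $P$ with $|\ph(\cdot,s)-P|\lesssim r\omega(r)$ on $B(q,r)$.
\item[(A3)] There are numbers $m_k\ge1$ such that
\[
\sum_{k\ge1}m_k^{-4/3}<\infty,\qquad \ep_k:=m_k\omega_k\to0,\qquad \sum_{k\ge1}m_k^2\|b_k\|_{L^2(\W)}^2<\infty.
\]
\end{enumerate}

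\begin{Pro}\label{pro:main}
Under these assumptions, the graph of $\ph$ over $\Omega$ is bi-Lipschitz rectifiable.
\end{Pro}

Put $\ell_k=m_kr_k$. Then $\ell_k\lesssim\ep_k$, and $b_k\lesssim\omega_k$ by (A2). Fix a nonnegative $\vartheta\in C_c^\infty(B(0,1))$ on $\G$ which has integral one and is even in $(x,y)$. Let
\[
\ph_k(q,s)=\int_\G\ph(q\delta_{r_k}w,s)\vartheta(w)\,dw,\qquad \psi_k=\ph_k-\ph_{k-1}.
\]
This smoothing reproduces affine functions. Letting the derivatives fall on the kernel, we get for $j\in\{k-1,k\}$ and every affine $P$
\begin{equation}\label{smooth}
\big\|w\mapsto\ph_j(q\delta_{r_k}w,s)-P(q\delta_{r_k}w)\big\|_{C^4(B(0,4))}\lesssim\avg_{B(q,6r_k)}|\ph(\cdot,s)-P|.
\end{equation}
With (A1) and (A2), and with all derivatives taken in $q$, this gives
\begin{equation}\label{smooth2}
|\ph_k-\ph|\lesssim r_k\omega_k,\qquad|\nabla_H\ph_k|\lesssim1,\qquad|\partial_t\ph_k|+|\nabla_H^2\ph_k|\lesssim\omega_k/r_k.
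\end{equation}

We regard $s$ as time. Let $F^k_{s',s}\colon\G\to\G$ be the flow of $V_{\ph_k(\cdot,\tau)}$ from time $\tau=s$ to time $\tau=s'$. These are contact diffeomorphisms, equal to the identity outside a fixed compact set. Below $k_0$ is a large integer, so that $\ep_k$ is as small as needed for $k>k_0$. By \eqref{smooth2} and the formula for the divergence,
\begin{equation}\label{jac}
\tfrac12\le\det DF^{k-1}_{s',s}\le2\qquad\text{if }k>k_0\text{ and }|s'-s|\le2\ell_k.
\end{equation}

\begin{Lem}\label{lem:traj}
Let $p=(q,s)$ range over a compact subset of $\Omega$ and let $h=|s'-s|$ be small enough. Then for every $k$
\[
d\big(F^k_{s',s}(q),\,q+\ph(p)(s'-s)\big)\lesssim h+(hr_k\omega_k)^{1/2}.
\]
\end{Lem}

\begin{proof}
Let $c(\tau)=F^k_{\tau,s}(q)$ for $\tau$ between $s$ and $s'$. Its Euclidean speed is bounded independently of $k$, so $(c(\tau),\tau)\in\Omega$. Let $D$ be the maximum of $d(c(\tau),q+\ph(p)(\tau-s))$. By (A1) and \eqref{smooth2},
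\[
|\ph_k(c(\tau),\tau)-\ph(p)|\lesssim r_k\omega_k+h+D.
\]
The curve $\tau\mapsto c(\tau)-\int_s^\tau\ph_k(c(u),u)\,du$ starts at $q$ and is horizontal with bounded speed (it is constant if $n=1$). Hence $D\lesssim h+(h(r_k\omega_k+h+D))^{1/2}$, and we absorb $D$ in the left side.
\end{proof}

We now define maps which conjugate $F^k$ to $F^{k-1}$, except at a discrete set of times.

\begin{Def}\label{def:Psi}
Let $\xi_k,\zeta_k$, for $k>k_0$, be independent random variables, uniformly distributed in $[0,1)$. Put
\[
R_k=\ell_k(\Z+\xi_k)\cup\ell_k(\Z+\zeta_k).
\]
Given $s\in\R$, let $I=[s_0,s_0+\ell_k)$ be the interval containing $s$ with $s_0\in\ell_k(\Z+\xi_k)$, and let $\sigma$ be the point of $\ell_k(\Z+\zeta_k)$ in $I$. Let $K_\sigma$ be the flow, for time $\ell_k$, of the autonomous field $V_{\psi_k(\cdot,\sigma)}$. Define
\[
\Psi_{k,s}=\begin{cases}
F^{k-1}_{s,s_0}\circ F^k_{s_0,s}&\text{if }s<\sigma,\\[2pt]
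F^{k-1}_{s,\sigma}\circ K_\sigma\circ F^{k-1}_{\sigma,s_0}\circ F^k_{s_0,s}&\text{if }s\ge\sigma,
\end{cases}
\]
and, for $k\ge k_0$,
\[
\Phi_{k,s}=F^{k_0}_{0,s}\circ\Psi_{k_0+1,s}\circ\dots\circ\Psi_{k,s}.
\]
For $p=(q,s)$, let $c(\tau)=F^{k-1}_{\tau,s}(q)$ and $I^*=[s_0-\ell_k,s_0+2\ell_k)$, and define
\[
a_k(p)=\frac{m_k}{\ell_k}\int_{I^*}b_k(c(\tau),\tau)\,d\tau+m_k\sum_{\tau\in I^*\cap\,\ell_k(\Z+\zeta_k)}b_k(c(\tau),\tau).
\]
\end{Def}

The last sum has three terms, so $a_k\lesssim\ep_k$. All the $a_k$ vanish outside a fixed compact set. If the closed interval between $s$ and $s'$ misses $R_k$, then $\Psi_{k,s}\circ F^k_{s,s'}=F^{k-1}_{s,s'}\circ\Psi_{k,s'}$. By induction, if it misses $R_j$ for all $k_0<j\le k$, then
\begin{equation}\label{conj}
\Phi_{k,s'}=\Phi_{k,s}\circ F^k_{s,s'}.
\end{equation}

The next two lemmas are proved in Section~\ref{app}. The factor $K_\sigma$ was inserted in order to obtain \eqref{mean}.

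\begin{Lem}\label{lem:local}
Let $k>k_0$, $p=(q,s)$ and $|s'-s|\le\ell_k$. Put $\chi(w)=F^{k-1}_{s',s}(q)\,\delta_{r_k}w$. Then $\chi^{-1}\circ\Psi_{k,s'}\circ\chi$ agrees on $B(0,2)$ with a map $\widetilde\Psi\colon\G\to\G$ such that $\|\widetilde\Psi-\mathrm{id}\|_{C^2}\lesssim a_k(p)$. Moreover,
\begin{equation}\label{mean}
\big|\Ex\,D_H\Psi_{k,s}(q)-\Id\big|\lesssim\Ex\,a_k(p)^2.
\end{equation}
\end{Lem}

\begin{Lem}\label{lem:matrix}
Let $A_j,A_j'$ be square matrices within distance $1/2$ of $\Id$. Suppose that $\sum_j|A_j-A_j'|\le K$, and that all products $A_1\cdots A_j$ and their inverses have norm at most $K$. Then all products $A_1'\cdots A_j'$ and their inverses are bounded in terms of $K$ only.
\end{Lem}

In the situation of Lemma~\ref{lem:local}, \eqref{dist} gives
\begin{equation}\label{move}
d(\Psi_{k,s'}(q'),q')\lesssim r_k\sqrt{a_k(p)}\qquad\text{for }q'\in B\big(F^{k-1}_{s',s}(q),2r_k\big).
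\end{equation}
Taking $s'=s$ and $k_0$ large, we obtain for all $(q,s)$ and $k>k_0$
\begin{equation}\label{crude}
d(\Psi_{k,s}(q),q)\le Cr_k\sqrt{\ep_k}\le\frac{r_k}4,\qquad|D_H\Psi_{k,s}(q)-\Id|\le Ca_k(q,s)\le\frac14.
\end{equation}
In particular $\Psi_{k,s}$ is $\frac54$-Lipschitz. Since $\sum_N(5/4)^Nr_N<\infty$, the limits
\[
T_{k,s}=\lim_{N\to\infty}\Psi_{k+1,s}\circ\dots\circ\Psi_{N,s},\qquad\Phi_s=\lim_{N\to\infty}\Phi_{N,s}=\Phi_{k,s}\circ T_{k,s}
\]
exist everywhere. We will show that $(q,s)\mapsto(\Phi_s(q),s)$ provides the required charts.

\begin{Lem}\label{lem:good}
Almost surely, almost every $p=(q,s)\in\W$ has the following properties.
\begin{enumerate}
\item $\sum_ka_k(p)^2<\infty$.
\item The products $D_H\Psi_{k_0+1,s}(q)\cdots D_H\Psi_{k,s}(q)$ and their inverses are bounded as $k\to\infty$.
\item $s$ belongs to no $R_j$, and as $j\to\infty$
\[
r_j\omega_j+\sum_{i\ge j}r_i\sqrt{a_i(p)}=o\big(\dist(s,R_j)\big).
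\]
\end{enumerate}
\end{Lem}

\begin{proof}
Since $I^*\subset[s-2\ell_k,s+2\ell_k]$, the Cauchy--Schwarz inequality gives
\[
\Ex\,a_k(p)^2\lesssim\frac{m_k^2}{\ell_k}\int_{|\tau-s|\le2\ell_k}b_k\big(F^{k-1}_{\tau,s}(q),\tau\big)^2\,d\tau.
\]
By \eqref{jac}, the numbers $e_k=\Ex\int_\W a_k^2$ satisfy $e_k\lesssim m_k^2\|b_k\|_{L^2}^2$, so they are summable. Hence $\sum_k\Ex\,a_k(p)^2<\infty$ for almost every $p$. Fix such a point. Then (1) holds almost surely.

The matrices $A_k=D_H\Psi_{k,s}(q)$ are independent. By \eqref{crude}, the centered matrices $M_k=A_k-\Ex A_k$ satisfy $|M_k|\le1/2$ and $\sum\Ex|M_k|^2<\infty$. The products $Q_k=(\Id+M_{k_0+1})\cdots(\Id+M_k)$ form a martingale, and their Hilbert--Schmidt norms satisfy
\[
\Ex\|Q_k\|^2\le(1+\Ex|M_k|^2)\,\Ex\|Q_{k-1}\|^2.
\]
Thus $Q_k$ converges almost surely. Also $\log\det(\Id+M_k)=\operatorname{tr}M_k+O(|M_k|^2)$ is the general term of an almost surely convergent series, so the limit is invertible. By \eqref{mean} we have $\sum|A_k-(\Id+M_k)|<\infty$, and Lemma~\ref{lem:matrix} shows that (2) holds almost surely. Fubini's theorem now gives the claim for (1) and (2).

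For (3), fix a positive integer $\Lambda$. For $i\ge j>k_0$ let
\[
B_{ij}=\big\{p=(q,s):\dist(s,R_j)<\Lambda\,2^{(i-j)/2}r_i\sqrt{a_i(p)}\big\}.
\]
We claim that
\begin{equation}\label{bad}
\Ex|B_{ij}|\lesssim\Lambda\,2^{-(i-j)/2}m_j^{-1}\,\Ex\int_\W\sqrt{a_i}.
\end{equation}
For fixed $s$, the event $\dist(s,R_j)<u$ has probability at most $4u/\ell_j$. This proves \eqref{bad} for $i>j$, since then $a_i$ is independent of $R_j$. For $i=j$, fix $\xi_j,\zeta_j$ and an interval $I=[s_0,s_0+\ell_j)$ as in Definition~\ref{def:Psi}. On $\G\times I$ substitute $q=F^{j-1}_{s,s_0}(q_0)$. In the variables $(q_0,s)$ the function $a_j$ depends on $q_0$ alone, and $\{s\in I:\dist(s,R_j)<u\}$ has length at most $4u$. Using \eqref{jac} and summing over $I$ gives \eqref{bad} in this case too.

As $a_i$ is supported in a fixed compact set, $\Ex\int\sqrt{a_i}\lesssim e_i^{1/4}$. H\"older's inequality, applied for each value of $i-j$, yields
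\[
\sum_{i\ge j>k_0}\Ex|B_{ij}|\lesssim\Lambda\Big(\sum_jm_j^{-4/3}\Big)^{3/4}\Big(\sum_ie_i\Big)^{1/4}<\infty.
\]
So almost surely, almost every $p$ lies in only finitely many $B_{ij}$. For such $p$ and large $j$ we have $\sum_{i\ge j}r_i\sqrt{a_i(p)}\le4\dist(s,R_j)/\Lambda$. Next, the event $\dist(s,R_j)<\Lambda r_j\omega_j$ has probability at most $4\Lambda\ep_jm_j^{-2}$, which is summable in $j$. We apply the Borel--Cantelli lemma and let $\Lambda\to\infty$. Since each $R_j$ is countable, (3) follows.
\end{proof}

From now on we fix values of $\xi_k,\zeta_k$ for which almost every $p$ has properties (1)--(3), and call such points \emph{good}.

\begin{Lem}\label{lem:distortion}
If $p=(q,s)$ is good, there is $K=K(p)$ such that $\Phi_{k,s}$ is $K$-bi-Lipschitz on $B(q,r_k/3)$ for every $k>k_0$.
\end{Lem}

\begin{proof}
Write $a_j=a_j(p)$. Take $q_k\in B(q,r_k)$ and define $q_{j-1}=\Psi_{j,s}(q_j)$ for $k_0<j\le k$. By \eqref{crude}, the points $w_j=\delta_{1/r_j}(q^{-1}q_j)$ lie in $B(0,2)$. By Lemma~\ref{lem:local} with $s'=s$, their Euclidean norms satisfy $|w_{j-1}|\le\frac12(|w_j|+Ca_j)$. Therefore
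\[
|w_j|\lesssim2^{j-k}+\sum_{i>j}2^{j-i}a_i,\qquad\sum_{k_0<j\le k}|w_j|^2\lesssim1+\sum_ia_i^2.
\]
The same lemma gives $|D_H\Psi_{j,s}(q_j)-D_H\Psi_{j,s}(q)|\lesssim a_j|w_j|$. By the Cauchy--Schwarz inequality, the sum of these differences is bounded independently of $k$ and $q_k$. Since
\[
D_H\Phi_{k,s}(q_k)=D_HF^{k_0}_{0,s}(q_{k_0})\,D_H\Psi_{k_0+1,s}(q_{k_0+1})\cdots D_H\Psi_{k,s}(q_k),
\]
Lemma~\ref{lem:good}(2) and Lemma~\ref{lem:matrix} bound $D_H\Phi_{k,s}$ and its inverse on $B(q,r_k)$ by some $K(p)$.

If $n=1$ we are done. Otherwise let $q',q''\in B(q,r_k/3)$. A geodesic joining them stays in $B(q,r_k)$, which gives the upper bound. The preimage of a geodesic joining their images is a horizontal curve from $q'$ to $q''$. Its part inside $B(q,r_k)$ has length at least $d(q',q'')$, which gives the lower bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:main}]
Fix a good point $p=(q,s)\in\Omega$. For $p'=(q',s')\neq p$ write $\rho=d_\ph(p,p')$ and $h=|s'-s|\le\rho$. By Remarks~\ref{rem:graph} and~\ref{rem:pieces}, it suffices to show that for small $\rho$ the quantity
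\begin{equation}\label{goal}
h+d(\Phi_s(q),\Phi_{s'}(q'))
\end{equation}
is comparable to $\rho$, with constants depending on $p$. The symbol $o(\cdot)$ will refer to $\rho\to0$.

Fix a large constant $\Lambda$. Let $k\ge k_0$ be the least integer such that
\begin{equation}\label{stop}
r_{k+1}<\Lambda\rho\qquad\text{or}\qquad\dist(s,R_{k+1})\le\rho.
\end{equation}
Since $s$ lies in no $R_j$, we have $k\to\infty$ as $\rho\to0$. For small $\rho$, minimality shows that $r_k\ge\Lambda\rho$ and that \eqref{conj} holds. Either alternative in \eqref{stop} implies
\begin{equation}\label{small}
r_k\omega_k=o(\rho),
\end{equation}
the second one by Lemma~\ref{lem:good}(3).

Let $\hat q=T_{k,s}(q)$ and $\hat q'=T_{k,s'}(q')$. We claim that
\begin{equation}\label{tail}
d(\hat q,q)+d(\hat q',q')=o(\rho).
\end{equation}
We treat $q'$; the same estimates apply with $(q,s)$ in place of $(q',s')$. In the expression $\Psi_{k+1,s'}\circ\dots\circ\Psi_{N,s'}(q')$, each $\Psi_{j,s'}$ is applied at a point within $r_j/4$ of $q'$, by \eqref{crude}. Again by \eqref{crude}, the indices with $r_j<\Lambda\rho$ contribute a total displacement $o(\rho)$. If $j>k$ and $r_j\ge\Lambda\rho$, then $h\le\ell_j$, and Lemma~\ref{lem:traj} gives
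\[
d\big(F^{j-1}_{s',s}(q),q'\big)\le C\big(\rho+\sqrt{\rho r_j}\big)\le r_j
\]
provided $\Lambda$ is large. By \eqref{move}, this index contributes at most $Cr_j\sqrt{a_j(p)}$. Such indices exist only if the second alternative of \eqref{stop} holds. By Lemma~\ref{lem:good}(3), their total contribution is then $o(\dist(s,R_{k+1}))=o(\rho)$. This proves \eqref{tail}.

Put $\tilde q=F^k_{s,s'}(\hat q')$. By \eqref{conj},
\begin{equation}\label{same}
\Phi_s(q)=\Phi_{k,s}(\hat q),\qquad\Phi_{s'}(q')=\Phi_{k,s}(\tilde q).
\end{equation}
We apply Lemma~\ref{lem:traj} at the point $(\hat q',s')$. Using \eqref{small} and the bound $|\ph(\hat q',s')-\ph(p)|\lesssim\rho$, we find
\[
d\big(\tilde q,\ \hat q'-\ph(p)(s'-s)\big)\lesssim\sqrt{h\rho}.
\]
By definition $d(q,q'-\ph(p)(s'-s))=\rho-h$. Together with \eqref{tail} this gives
\[
\big|h+d(\hat q,\tilde q)-\rho\big|\le C\sqrt{h\rho}+o(\rho),
\]
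where $C$ does not depend on $\Lambda$. Since $C\sqrt{h\rho}\le\rho/4+C^2h$, we conclude that $h+d(\hat q,\tilde q)\approx\rho$ for small $\rho$, with constants independent of $\Lambda$. As $r_k\ge\Lambda\rho$ and $\Lambda$ is large, both $\hat q$ and $\tilde q$ lie in $B(q,r_k/3)$. By \eqref{same} and Lemma~\ref{lem:distortion}, the quantity \eqref{goal} is comparable to $\rho$.
\end{proof}

\section{From continuity of the normal to rectifiability}\label{suff}

We now check the assumptions of Proposition~\ref{pro:main} in our two applications.

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
The claim is local. Let $S=\{f=0\}$ near a given point. After applying an isometric automorphism we may assume $Y_nf\ne0$ there. By the implicit function theorem \cite[Theorem~6.5]{FSSC01}, $S$ is locally the graph of a continuous function $\ph$ over an open subset of $\W$. Integration along geodesics gives, locally uniformly,
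\[
f(p')-f(p)=\nabla_Hf(p)\cdot(x'-x,y'-y)+o(d(p,p')).
\]
Taking $p,p'\in S$ and using \eqref{dist}, we see that $\ph$ is intrinsic Lipschitz on a smaller open set.

Let $Z$ be one of the fields $X_i,Y_i$ with $i<n$. The function $(\tau,\eta)\mapsto f(q\exp(\tau Z),s,\eta)$ has continuous partial derivatives $Zf$ and $Y_nf$. By the classical implicit function theorem, $Z\ph$ exists and equals $-Zf/Y_nf$ at the corresponding point of $S$. This is a quotient of components of $\mathbf n$. Hence
\begin{equation}\label{slice}
|\nabla_H\ph(q,s)-\nabla_H\ph(q',s)|\lesssim\omega(d(q,q')),
\end{equation}
where $\nabla_H$ acts in the variable $q\in\G$. Multiply $\ph$ by a smooth cutoff equal to one on a neighborhood $\Omega$ of the base point. Then (A1) holds and \eqref{slice} holds globally. Integrating \eqref{slice} along geodesics gives (A2), with $P$ the affine function having the same value and horizontal gradient as $\ph(\cdot,s)$ at $q$.

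With this choice of $P$, \eqref{smooth} shows that $|\nabla_H(\ph-\ph_j)|\lesssim\omega_j$. By \eqref{smooth2} we also have $b_k[\ph_j(\cdot,s)]\lesssim2^{j-k}\omega_j$ for $k\ge j$. All these functions are supported in a fixed compact set, and $b_k[\cdot]$ is subadditive. Applying Theorem~\ref{thm:dor} to $(\ph-\ph_j)(\cdot,s)$ and integrating in $s$, we obtain
\begin{equation}\label{tailL2}
\sum_{k\ge j}\|b_k\|_{L^2(\W)}^2\lesssim\omega_j^2.
\end{equation}

Recall \eqref{kappa}. For $2^\nu\le k<2^{\nu+1}$ set $m_k=\max\{1,(2^{\nu/2}/v_\nu)^{3/5}\}$. For large $\nu$, with $k$ ranging over this block, we have
\[
\sum_km_k^{-4/3}=\kappa_\nu,\qquad(m_k\omega_k)^2\le(m_kv_\nu)^2=\kappa_\nu,\qquad\sum_km_k^2\|b_k\|_{L^2}^2\lesssim\kappa_\nu,
\]
where the last bound uses \eqref{tailL2} with $j=2^\nu$. Since $\sum\kappa_\nu<\infty$, (A3) holds and Proposition~\ref{pro:main} applies.
\end{proof}

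\begin{proof}[Proof of Theorem~\ref{thm:H1}]
The hypotheses give (A1) with $\Omega=\W$, and (A2) with $P$ constant. In particular $\|b_k\|_{L^2}\lesssim\omega_k$. Since $\sum\omega_k^{4/5}<\infty$, (A3) holds with $m_k=\max\{1,\omega_k^{-3/5}\}$.
\end{proof}

\section{From porosity to unrectifiability}\label{nec}

In this section $\varrho_j=4^{-j}$, and $\Delta_j$ is the third difference in the variable $x\in\R$:
\[
\Delta_jg(x)=g(x+3\varrho_j)-3g(x+2\varrho_j)+3g(x+\varrho_j)-g(x).
\]
The following proposition compares a directional derivative along four parallel lines.

\begin{Pro}\label{pro:holes}
Let $\ph\colon\R\to\R$ be continuous, let $u\in C^{1,1}(\R^2)$, and suppose $\partial_su(x,s)=\ph(x)$ on a compact set $E$. Then for every $\delta>0$ there are measurable sets $E_j\subset E$ such that
\[
\limsup_{j\to\infty}|E\setminus E_j|\le\delta\qquad\text{and}\qquad\sum_{j\ge1}\Big(\frac1{\varrho_j}\int_{E_j}|\Delta_j\ph(x)|\,dx\,ds\Big)^{4/5}<\infty.
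\]
\end{Pro}

\begin{proof}
We may assume that $u$ has compact support and that $E\subset I\times I$ for a bounded open interval $I$. Let $\alpha_j=\varrho_j^{-2}\|\Delta_ju\|_{L^2}$. Since $\sum_j\varrho_j^{-4}|e^{\ii\varrho_j\xi}-1|^6\lesssim\xi^4$ and $\partial_x^2u\in L^2$, Plancherel's theorem gives $\sum\alpha_j^2<\infty$. Put
\[
A_j=2^{-j}+\delta^{-1/2}\sum_{i\ge1}2^{-|i-j|}\alpha_i,\qquad\lambda_j=A_j\varrho_j^2.
\]
Then $\sum A_j^2<\infty$ and $\lambda_{j+1}\le\lambda_j/8$. Define
\[
E_j=\big\{(x,s):(x+i\varrho_j,s)\in E\text{ for }i=0,1,2,3,\ \ |\Delta_ju(x,s)|<\lambda_j\big\}.
\]
Chebyshev's inequality and continuity of translations in $L^1$ give $|E\setminus E_j|\le\delta+o(1)$.

If the slice $E^x=\{s:(x,s)\in E\}$ is nonempty, we call the components $J$ of $I\setminus E^x$ its \emph{holes}, and put
\[
H_j(x)=\sum_J\min\{|J|^2,\lambda_j\}.
\]
Otherwise we put $H_j(x)=0$. Since $\lambda_j$ decreases at least geometrically,
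\[
\sum_j\frac{H_j(x)}{\sqrt{\lambda_j}}=\sum_J|J|\sum_j\min\Big\{\frac{|J|}{\sqrt{\lambda_j}},\frac{\sqrt{\lambda_j}}{|J|}\Big\}\lesssim|I|.
\]
Hence the numbers $\theta_j=\lambda_j^{-1/2}\int H_j(x)\,dx$ are summable.

Fix $j$ and $x$ such that the slice $E_j^x$ is nonempty. Let $D(s)=\Delta_ju(x,s)$. Since $\partial_su$ is Lipschitz,
\begin{equation}\label{four}
|D'(s)-\Delta_j\ph(x)|\lesssim\sum_{i=0}^3\dist(s,E^{x+i\varrho_j}).
\end{equation}
Remove from $I$ all holes of these four slices which are longer than $\sqrt{\lambda_j}$, and let $N$ be their number. The remaining set $I'$ contains $E_j^x$ and is a union of at most $N+1$ intervals. The truncation of $D$ at the levels $\pm\lambda_j$ has derivative $D'\mathbf 1_{\{|D|<\lambda_j\}}$ almost everywhere. Therefore
\[
\Big|\int_{I'\cap\{|D|<\lambda_j\}}D'\,ds\Big|\le2\lambda_j(N+1).
\]
The integral over $I'$ of the right side of \eqref{four} is at most the sum of $|J|^2$ over the holes that were not removed. It follows that
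\[
|\Delta_j\ph(x)|\,|E_j^x|\lesssim\lambda_j+\sum_{i=0}^3H_j(x+i\varrho_j).
\]
Integrating over $x\in I$ gives
\[
\frac1{\varrho_j}\int_{E_j}|\Delta_j\ph|\lesssim A_j\varrho_j+\sqrt{A_j}\,\theta_j.
\]
The first term decays geometrically. For the second, H\"older's inequality gives $\sum A_j^{2/5}\theta_j^{4/5}\le(\sum A_j^2)^{1/5}(\sum\theta_j)^{4/5}<\infty$.
\end{proof}

Next we need a function whose derivative spreads its oscillation evenly over many scales. We use the bounded products of Salem and Zygmund \cite{SZ47}.

\begin{Lem}\label{lem:example}
Suppose \eqref{cond} fails. Then there is $\ph\in C^1(\R)$ with $|\ph'(x)-\ph'(x')|\lesssim\omega(|x-x'|)$ such that, for every $u\in C^{1,1}(\R^2)$, the set $\{(x,s):\partial_su(x,s)=\ph(x)\}$ has measure zero.
\end{Lem}

\begin{proof}
Recall \eqref{kappa}. We have $\sum\kappa_\nu=\infty$. Group the indices $\nu\ge4$ according to the interval $(2^{-l-1},2^{-l}]$ that contains $v_\nu$. Each group is finite, and the sum of $\kappa_\nu$ over a group is comparable to its last term. Keep only the last index of each group, and then discard the indices with $\kappa_\nu<2^{-\nu}$. The remaining set $\cN$ satisfies
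\begin{equation}\label{select}
\sum_{\nu\in\cN}\kappa_\nu=\infty,\qquad\sum_{\nu\in\cN,\ \nu\ge\mu}v_\nu\lesssim v_\mu\ \text{ for all }\mu,\qquad v_\nu\ge4^{-\nu}\ \text{ for }\nu\in\cN.
\end{equation}
For $\nu\in\cN$, write $M=M_\nu=2^{\nu-4}$ and define, for $3M\le j\le4M$,
\[
\Pi_j(x)=\prod_{3M<l\le j}\big(1+\ii M^{-1/2}\cos(4^lx)\big).
\]
Then $|\Pi_j|\le(1+1/M)^{M/2}<2$. Put
\begin{equation}\label{gnu}
g_\nu(x)=\operatorname{Im}\Pi_{4M}(x)=M^{-1/2}\sum_{3M<l\le4M}\cos(4^lx)\operatorname{Re}\Pi_{l-1}(x).
\end{equation}
The trigonometric polynomial $\Pi_{l-1}$ has mean one and degree at most $4^l/3$. So the frequencies of the $l$th term of \eqref{gnu} have absolute value between $\frac23 4^l$ and $\frac43 4^l$, and the Fourier coefficient of $g_\nu$ at $4^l$ is $M^{-1/2}/2$. The function $g_\nu$ has mean zero and period $2\pi4^{-3M}$. Let $f_\nu$ be its primitive with mean zero. By periodicity and Bernstein's inequality,
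\begin{equation}\label{fnu}
|f_\nu|\lesssim4^{-3M},\qquad|f_\nu'|\le2,\qquad|f_\nu''|\lesssim4^{4M}=2^{2^{\nu-1}}.
\end{equation}
We define $\ph=\sum_{\nu\in\cN}v_\nu f_\nu$. It is of class $C^1$ by \eqref{select}.

Let $r=|x-x'|$. By \eqref{select}, the indices with $2^{-2^\nu}\le r$ contribute at most $C\omega(r)$ to $|\ph'(x)-\ph'(x')|$. For every other index, concavity gives $v_\nu r\le2^{-2^\nu}\omega(r)$, so by \eqref{fnu} its contribution is at most $C2^{-2^{\nu-1}}\omega(r)$. This proves the required continuity of $\ph'$.

Now let $\nu\in\cN$ and $3M<j\le4M$, and put $\beta_j=v_\nu M^{-1/2}$. These ranges of $j$ are disjoint for different $\nu$. By the inequalities of Bohr and Bernstein, the mean zero primitive of the $l$th term of \eqref{gnu} is bounded by $CM^{-1/2}4^{-l}$, and its third derivative by $CM^{-1/2}16^l$. Hence
\[
|\Delta_jf_\nu|\lesssim M^{-1/2}\sum_l\min\{4^{-l},16^l\varrho_j^3\}\lesssim M^{-1/2}\varrho_j.
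\]
Thus the functions $M^{1/2}\varrho_j^{-1}e^{-\ii4^jx}\Delta_jf_\nu(x)$ are uniformly bounded. They have period $2\pi4^{-3M}$ and mean $c_0=(e^{\ii}-1)^3/(2\ii)\ne0$, so they converge weakly$^*$ to $c_0$ as $j\to\infty$.

The other terms of $\ph$ are negligible at this scale. Indeed, \eqref{fnu} gives $|\Delta_jf_\mu|\lesssim4^{2M}\varrho_j^2$ for $\mu<\nu$, and $|\Delta_jf_\mu|\lesssim4^{-6M}$ for $\mu>\nu$. Their total contribution to $\Delta_j\ph$ is therefore $O(4^{-M}\varrho_j)$, which is $o(\beta_j\varrho_j)$ by \eqref{select}. Consequently, along our indices $j$ and for every compact $E\subset\R^2$,
\begin{equation}\label{lower}
\sup_j\Big\|\frac{\Delta_j\ph}{\beta_j\varrho_j}\Big\|_\infty<\infty,\qquad\liminf_{j\to\infty}\int_E\frac{|\Delta_j\ph(x)|}{\beta_j\varrho_j}\,dx\,ds\ge|c_0||E|.
\end{equation}

Suppose $\partial_su=\ph(x)$ on a compact set $E$ of positive measure. Apply Proposition~\ref{pro:holes} with $\delta$ small. By \eqref{lower}, we have $\varrho_j^{-1}\int_{E_j}|\Delta_j\ph|\ge\frac12|c_0||E|\beta_j$ for all but finitely many of our indices. Hence $\sum\beta_j^{4/5}<\infty$. But
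\[
\sum_j\beta_j^{4/5}=\sum_{\nu\in\cN}M_\nu^{3/5}v_\nu^{4/5}\approx\sum_{\nu\in\cN}\kappa_\nu=\infty,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Take $\ph$ from Lemma~\ref{lem:example} and let $S=\{y_n=\ph(x_1)\}$. The horizontal gradient of $y_n-\ph(x_1)$ is $Y_n-\ph'(x_1)X_1$, so $S$ is of class $C^{1,\omega}_H$.

Suppose that $f\colon A\subset\W\to S$ is Lipschitz and $\cH^{2n+1}(f(A))>0$. We may assume $A$ compact. By Theorem~\ref{thm:pansu}, the differential $L_p$ exists and is injective on a set of density points of $A$ which has positive measure. Fix such a point $p$, and let $\mu$ be the value of $\ph'$ at the $x_1$ coordinate of $f(p)$. At a density point every direction can be approximated within $A$. Since $f(A)\subset S$, it follows that $L_p$ maps the first layer of $\W$ into the hyperplane
\[
\{(x,y)\in\R^{2n}:y_n=\mu x_1\}.
\]
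Both spaces have dimension $2n-1$, so this map is onto.

Let $B$ be the $n\times n$ matrix with $B_{1n}=B_{n1}=\mu$ and all other entries zero. The subspace $\{(x,Bx):x\in\R^n\}$ lies in the hyperplane, and it is commutative because $B$ is symmetric. As $L_p$ is an injective homomorphism, its preimage is a commutative $n$-dimensional subspace $N$ of the first layer of $\W$. The $x$ component of $L_p$ is invertible on $N$. Invertibility is an open condition, and the family of commutative $n$-dimensional subspaces is separable. Hence a single $N$ has this property for all $p$ in a set $A'\subset A$ of positive measure.

Each left coset of $\exp N$ is isometric to $\R^n$. By Fubini's theorem, one of them meets $A'$ in a set of positive $n$-dimensional measure. Restricted to this set, the $x$ component of $f$ is bi-Lipschitz at every point. By Remark~\ref{rem:pieces}, it is bi-Lipschitz on a compact subset of $A$ in this coset which has positive $n$-dimensional measure. Inverting it, we obtain a compact set $E\subset\R^n$ with $|E|>0$ and a Lipschitz map $E\to S$ of the form $x\mapsto(x,y(x),t(x))$. By \eqref{dist},
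\[
|y(x')-y(x)|\lesssim|x'-x|,\qquad|t(x')-t(x)-y(x)\cdot(x'-x)|\lesssim|x'-x|^2
\]
for $x,x'\in E$. These are the hypotheses of Whitney's extension theorem \cite[Chapter~VI, Theorem~4]{Ste70}, which gives $u\in C^{1,1}(\R^n)$ with $\nabla u=y$ on $E$. In particular $\partial_{x_n}u=\ph(x_1)$ on $E$. By Fubini's theorem we can fix $x_2,\dots,x_{n-1}$ so that this holds for a set of $(x_1,x_n)$ of positive measure. This contradicts Lemma~\ref{lem:example}.
\end{proof}

\section{Appendix}\label{app}

\subsection{Proof of Lemma~\ref{lem:local}}

Write $r=r_k$, $\ell=\ell_k$ and $c(\tau)=F^{k-1}_{\tau,s}(q)$. We use the moving charts $\chi_\tau(w)=c(\tau)\delta_rw$, so that $\chi=\chi_{s'}$.

Let $P_\tau$ be the affine function with the same value and horizontal gradient as $\ph_{k-1}(\cdot,\tau)$ at $c(\tau)$. Then $c'(\tau)=V_{P_\tau}(c(\tau))$. Since $V_{P_\tau}$ is right invariant, $\partial_\tau\chi_\tau(w)=V_{P_\tau}(\chi_\tau(w))$ for every $w$. In the moving charts, $F^{k-1}$ and $F^k$ are therefore the flows of $U_\tau$ and $U_\tau+Z_\tau$ respectively, where
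\[
U_\tau=V_{r^{-2}(\ph_{k-1}(\cdot,\tau)-P_\tau)\circ\chi_\tau},\qquad Z_\tau=V_{r^{-2}\psi_k(\cdot,\tau)\circ\chi_\tau}.
\]
In the chart $\chi_\sigma$, the map $K_\sigma$ is the flow of $Z_\sigma$ for time $\ell$.

Apply \eqref{smooth} at $(c(\tau),\tau)$, with $P$ the minimizer in the definition of $b_k$. This also bounds the value and the horizontal gradient of $(P_\tau-P)\circ\chi_\tau$ at $0$. We obtain
\begin{equation}\label{UZ}
\|U_\tau\|_{C^3(B(0,4))}+\|Z_\tau\|_{C^3(B(0,4))}\lesssim\frac{b_k(c(\tau),\tau)}r\lesssim\frac{\ep_k}\ell.
\end{equation}
The map $\Psi_{k,s'}$ is a composition of at most four flows, each for time at most $\ell$. For $k_0$ large, orbits starting in $B(0,2)$ thus remain in $B(0,3)$. We may therefore multiply $U_\tau$ and $Z_\tau$ by a fixed cutoff, equal to one on $B(0,3)$ and supported in $B(0,4)$, without changing the composition on $B(0,2)$. Let $\widetilde\Psi$ be the composition after this change.

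Let $\Xi_{\tau',\tau}$ be the flow of $U$, and let $\Xi'_{\tau',\tau}$ be that of $U+Z$. Put $\widetilde Z_\tau=(\Xi_{s',\tau})_*Z_\tau$. For $|\tau-s'|\le\ell$, \eqref{UZ} shows that $\Xi_{s',\tau}$ and its inverse are $C^3$-close to the identity. Hence
\[
\|\widetilde Z_\tau\|_{C^2}\lesssim b_k(c(\tau),\tau)/r.
\]
The maps $\Gamma_\tau=\Xi_{s',\tau}\circ\Xi'_{\tau,s'}$ satisfy $\Gamma_{s'}=\mathrm{id}$ and $\partial_\tau\Gamma_\tau=\widetilde Z_\tau\circ\Gamma_\tau$.

Let $s_0'$ and $\sigma'$ be the times attached to $s'$ in Definition~\ref{def:Psi}. They belong, as does $s'$, to the interval $I^*$ attached to $s$. If $s'<\sigma'$, then $\widetilde\Psi=\Gamma_{s_0'}$. If $s'\ge\sigma'$, then $\widetilde\Psi$ is $\Gamma_{s_0'}$ followed by the flow of $\widetilde Z_{\sigma'}$ for time $\ell$. In either case, $\widetilde\Psi$ is the flow of a time dependent field whose $C^2$ norm has time integral at most $Ca_k(p)$. The time integral of the field itself is
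\[
\Upsilon=\ell\,\mathbf 1_{\{\sigma'\le s'\}}\widetilde Z_{\sigma'}-\int_{s_0'}^{s'}\widetilde Z_\tau\,d\tau.
\]
By Gronwall's inequality, this flow stays within $Ca_k(p)$ of the identity in $C^2$ at all times. This proves the first claim. Inserting this bound in the integral equation of the flow gives
\[
\|\widetilde\Psi-\mathrm{id}-\Upsilon\|_{C^1}\lesssim a_k(p)^2.
\]

Finally let $s'=s$. The fields $\widetilde Z_\tau$ are not random. Given $\xi_k$, the time $\sigma$ is uniformly distributed in $[s_0,s_0+\ell)$, so $\Ex\Upsilon=0$. The matrix $D_H\Psi_{k,s}(q)=D_H\widetilde\Psi(0)$ depends linearly on the first derivatives of $\widetilde\Psi$ at $0$, and \eqref{mean} follows. \qed

\subsection{Proof of Lemma~\ref{lem:matrix}}

We may assume $K\ge1$. Let $Q_j=A_1\cdots A_j$ and $Q_j'=A_1'\cdots A_j'$, with $Q_0=Q_0'=\Id$. Then
\begin{align*}
Q_j'Q_j^{-1}&=Q_{j-1}'Q_{j-1}^{-1}\big(\Id+Q_{j-1}(A_j'-A_j)Q_j^{-1}\big),\\
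Q_j(Q_j')^{-1}&=\big(\Id+Q_{j-1}(A_j-A_j')(A_j')^{-1}Q_{j-1}^{-1}\big)Q_{j-1}(Q_{j-1}')^{-1}.
\end{align*}
Since $|(A_j')^{-1}|\le2$, induction bounds both left sides by $\exp(2K^3)$. Hence $Q_j'$ and its inverse have norm at most $K\exp(2K^3)$. \qed

\end{document}
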